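\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theoremAlph}{Theorem}
\renewcommand{\thetheoremAlph}{\Alph{theoremAlph}}
\newtheorem{corollaryAlph}[theoremAlph]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\BE}{\widetilde{\mathrm{Ric}}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diam}{\operatorname{diam}}

\title{Blow-ups and the gap between positive Ricci and\\ positive Bakry--\'Emery Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
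\keywords{Bakry--\'Emery Ricci curvature, positive Ricci curvature, blow-up, fundamental group, collapsing}
\subjclass[2020]{53C20, 53C21, 53C23, 57R20}

\begin{document}

\begin{abstract}
We construct closed $8$-manifolds that carry a weighted metric of positive $q$-Bakry--\'Emery Ricci curvature for every $q>0$, but no Riemannian metric of non-negative Ricci curvature. They admit positive scalar curvature, and each of them is a blow-up of a manifold of positive Ricci curvature with the same fundamental group. The proof rests on a new obstruction: for certain finite fundamental groups, non-negative Ricci curvature forces a relation between Stiefel--Whitney classes.
\end{abstract}

\maketitle

\section{Introduction}

For a Riemannian manifold $(M^n,g)$, a smooth function $f$ on $M$ and $q\in(0,\infty]$, the \emph{$q$-Bakry--\'Emery Ricci tensor} is
\[ \BE_q=\Ric+\Hess f-\frac1q\,df\otimes df. \]
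The condition $\BE_q>0$ becomes more restrictive as $q$ decreases, and $\Ric>0$ is its formal limit as $q\to0$. The two conditions are closely linked. Lott \cite{Lo03} proved that a closed manifold $M$ with $\BE_q>0$ has finite fundamental group, and that $M\times S^k$ then admits $\Ric>0$ for $k\geq\max\{2,q\}$.

Reiser and Tripaldi \cite{RT24} showed that the weighted condition is well suited to surgery. For every $q>0$ it survives connected sums with $\C P^{n/2}$, which is not known for $\Ric>0$. They asked whether a closed manifold with $\BE_q>0$ always admits $\Ric>0$ \cite[Question A.1]{RT24}. Wei and Wylie had raised a similar problem \cite[Question 7.5]{WW09}.

For large $q$, Li \cite{Li26} recently found counterexamples, namely the homotopy spheres with non-zero $\alpha$-invariant. These are detected by scalar curvature, and they do not admit $\BE_q>0$ for $q\leq4$ \cite[Proposition A.2]{RT24}. This leaves two questions.

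\begin{question}\label{Q:all_q}
Suppose that a closed manifold admits $\BE_q>0$ for \emph{every} $q>0$. Does it admit $\Ric>0$?
\end{question}

\begin{question}\label{Q:obstr}
In a given dimension, is the existence of a metric of $\Ric>0$ on a closed manifold decided by its fundamental group and the existence of a metric of positive scalar curvature?
\end{question}

Our main result answers both in the negative.

\begin{theoremAlph}\label{T:main}
There are infinitely many closed $8$-manifolds $M'$ with the following properties.
\begin{enumerate}
\item For every $q\in(0,\infty]$, $M'$ admits a weighted metric of $\BE_q>0$. It also admits a metric of positive scalar curvature.
\item $M'$ admits no Riemannian metric of $\Ric\geq0$.
\item $M'$ is the blow-up, along a submanifold with trivial normal bundle $\C^2$, of a closed manifold $M$ of $\Ric>0$ with $\pi_1(M)\cong\pi_1(M')$.
\end{enumerate}
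\end{theoremAlph}

Theorem \ref{T:main} combines three results. The first concerns connected sums along a submanifold. Let $S\times D^m\subseteq M$ be a tubular neighbourhood of a closed submanifold $S$, and let $N$ be a closed $m$-manifold. We set
\[ M\#_SN=\big(M\setminus (S\times D^m)^\circ\big)\cup_{S\times S^{m-1}}\big(S\times(N\setminus {D^m}^\circ)\big). \]
For $N=\overline{\C P}{}^2$ this is the blow-up along $S$. Following Burdick \cite{Bu19}, a \emph{core metric} on $N$ is a metric of $\Ric>0$ on $N\setminus{D^m}^\circ$ whose boundary is round and strictly convex. Perelman \cite{Pe97} constructed one on $\C P^2$.

\begin{theoremAlph}\label{T:blowup}
Suppose that $M$ is closed and admits $\Ric>0$, and that $N^m$, $m\geq3$, admits a core metric. Then $M\#_SN$ admits $\BE_q>0$ for all $q\in(0,\infty]$, as well as positive scalar curvature.
\end{theoremAlph}

When $S$ is a point, the weighted statement is contained in \cite[Theorem B]{RT24}. See also Hupp--Naber--Wang \cite{HNW23}, and Antonelli--Xu \cite{AX25} for connected sums under spectral Ricci bounds. Theorem \ref{T:blowup} is the easy part of the argument. Theorem \ref{T:main} shows that it fails for $q=0$.

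The other two results concern the groups
\[ \Gamma_p=(\Z/p)^3\rtimes(A_5\times\Z/2), \]
where $p\equiv\pm1\pmod 5$ is a prime. Here $A_5$ acts through an icosahedral representation and $\Z/2$ acts by $-1$, see Subsection \ref{SS:groups}.

\begin{theoremAlph}\label{T:exist}
For each such $p$ there is a closed, non-orientable $8$-manifold of $\Ric>0$ with fundamental group $\Gamma_p$.
\end{theoremAlph}

The universal cover is obtained from $S^2\times T^6$ by surgeries along families of circles. They are modelled on the Schwarzschild metric, an idea that goes back to Sha--Yang \cite{SY91} and Anderson \cite{An92}, and on its periodic version due to Myers \cite{My87} and Korotkin--Nicolai \cite{KN94}. The latter also serves as a filling in the recent preprint \cite{DC26}.

\begin{theoremAlph}\label{T:obstr}
There is $p_0$ such that the following holds for $p\geq p_0$. Let $M$ be a closed, non-orientable $8$-manifold of $\Ric\geq0$ with $\pi_1(M)\cong\Gamma_p$, and let $M_1$ be the cover corresponding to $(\Z/p)^3\rtimes\Z/2$. Then
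\[ w_1(M_1)\,w_2(M_1)=0\in H^3(M_1;\Z/2). \]
\end{theoremAlph}

The idea is that $\Gamma_p$ uses up all eight dimensions. The icosahedral representation is defined over $\Q(\sqrt5)$ but not over $\Q$. Hence the orbits of $(\Z/p)^3$ look like lattices of rank six, although the group has only three generators. The group $A_5$ needs two further dimensions to act on. Together this forces the universal cover to be almost Euclidean along the preimage of some orientation-reversing loop, where it cannot hide any topology. A weight supplies an additional fraction of a dimension, and that is enough to destroy this rigidity.

Several ingredients have precedents. That maximal rank forces regularity is the theme of Colding's torus theorem \cite{Co97} and of Naber--Zhang \cite{NZ16}. Comparing local fundamental groups at different generic points is central to Kapovitch--Wilking \cite{KW11}. We carry out this comparison with a volume estimate of Colding--Naber \cite{CN12}, applied to auxiliary flat torus bundles.

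With Lott's theorem we obtain the following.

\begin{corollaryAlph}
There is a closed manifold $M'$ of positive scalar curvature such that $M'\times S^2$ admits $\Ric>0$, while $M'$ does not admit $\Ric\geq0$.
\end{corollaryAlph}

Our method needs a large fundamental group, and it gives no explicit value for $p_0$. It does not settle Questions \ref{Q:all_q} and \ref{Q:obstr} for simply-connected manifolds, nor the problem of ordinary connected sums \cite[Question 1.1]{RT24}.

Section \ref{S:prelim} collects the tools. Theorems \ref{T:blowup}, \ref{T:exist} and \ref{T:obstr} are proved in Sections \ref{S:blowup}, \ref{S:exist} and \ref{S:obstr}, which are independent of each other. Theorem \ref{T:main} is deduced in Section \ref{S:main}.

\section{Preliminaries}\label{S:prelim}

\subsection{Curvature formulae and gluing}

On an $n$-manifold we have
\begin{equation}\label{EQ:conf}
\Ric^{e^{2\phi}g}=\Ric^g-(n-2)(\Hess\phi-d\phi\otimes d\phi)-\big(\Delta\phi+(n-2)|d\phi|^2\big)g.
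\end{equation}
The next lemma is a version of the well-known time change of a diffusion operator, cf.\ \cite{St18,CMT23}.

\begin{lemma}\label{L:spectral}
Let $n\geq3$. Suppose that for each $\varepsilon>0$ the manifold $M^n$ carries a metric $g$ and a function $u>0$ with $\Ric>\varepsilon\frac{\Delta u}{u}g$. Then $M$ admits $\BE_q>0$ for all $q$, and positive scalar curvature.
\end{lemma}

\begin{proof}
Let $\varepsilon^{-1}=n-2+(n-2)^2/q$ and $\phi=\varepsilon\log u$. By \eqref{EQ:conf}, the metric $e^{2\phi}g$ with $f=(n-2)\phi$ satisfies
\[ \BE_q=\Ric^g-(\Delta\phi) g-\varepsilon^{-1}d\phi\otimes d\phi\geq\Ric^g-\varepsilon\tfrac{\Delta u}{u}g>0. \]
For $n\varepsilon=\frac{4(n-1)}{n-2}$, the trace of the hypothesis says that $u^{4/(n-2)}g$ has positive scalar curvature.
\end{proof}

Let $(B,g_B)$ be a surface with Gauss curvature $K$, let $U_l$ be functions on $B$, and let $\bar U=\sum_lU_l$. The Ricci tensor of $g_B+\sum_le^{2U_l}dy_l^2$ has no mixed terms, and
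\begin{equation}\label{EQ:torus}
\begin{aligned}
\Ric(e^{-U_l}\partial_{y_l},e^{-U_l}\partial_{y_l})&=-\Delta U_l-\langle\nabla \bar U,\nabla U_l\rangle,\\
\Ric|_{TB}&=Kg_B-\Hess \bar U-\sum_ldU_l\otimes dU_l.
\end{aligned}
\end{equation}
The sign of the first expression depends only on the conformal class of $g_B$.

\begin{theorem}[{\cite{Pe97}, see also \cite[Theorem 3.1]{RT24}}]\label{T:glue}
Glue two Riemannian manifolds along an isometry of compact boundary components, near which both have $\Ric>0$. If the sum of the outward second fundamental forms is non-negative, then the metric can be smoothed in an arbitrarily small neighbourhood of the seam, with $\Ric>0$ there.
\end{theorem}

\begin{theorem}[\cite{Eh76}]\label{T:Ehrlich}
A closed, connected manifold with $\Ric\geq0$ everywhere and $\Ric>0$ at one point admits a metric of $\Ric>0$.
\end{theorem}

\subsection{Limit spaces}

Let $Z$ and $Z_i$ be complete $n$-manifolds of $\Ric\geq0$, and let $(Z_i,z_i)\to(X,z)$ in the pointed Gromov--Hausdorff sense. A point is \emph{$k$-regular} if all its tangent cones are $\R^k$. We use the following facts.

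\begin{enumerate}
\item[(L1)] \cite{Co97,CC96,CC97} Regular points are dense in $X$, and lines in $X$ split off isometrically. If $Z_i=\tilde Z_i/H_i$, then a Euclidean factor of $X$ lifts to a Euclidean factor of the limit of the $\tilde Z_i$, on which the limit group acts trivially. If the sequence collapses, then $X$ has Hausdorff dimension at most $n-1$. If it does not collapse, then volumes converge and $X$ is not a half-space. If moreover $X$ has Euclidean volume growth, then its tangent cones at infinity are metric cones, and $X=\R^n$ if one of them is $\R^n$.

\item[(L2)] \cite{Gi13,KL16} If $X=\R^j\times X'$, $j\geq0$, has a $k$-regular point with $k\leq j+1$, then $X'$ is a point or a connected $1$-manifold, possibly with boundary. In particular, $A_5$ has no non-trivial isometric action on $X'$.

\item[(L3)] \cite[Corollary 3.7]{CN12} For $\delta>0$ there is $C=C(n,\delta)$ such that every minimising unit-speed geodesic $c\colon[0,L]\to Z$ satisfies $\vol B_r(c(s))\leq C\vol B_r(c(t))$ for $s,t\in[\delta L,(1-\delta)L]$ and $r\leq L/C$.

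\item[(L4)] Suppose that $B_R(z)$ contains a $k$-regular point. For large $i$ there are sets $\mathcal S_i\subseteq B_R(z_i)$, containing a fixed positive fraction of the volume, such that every limit of $(r_i^{-1}Z_i,x_i)$ with $x_i\in\mathcal S_i$ and $r_i\to0$ splits off $\R^k$.

To see this, take a harmonic $\varepsilon$-splitting map to $\R^k$ on a small ball near the regular point \cite{CC96}. Let $\mathcal S_i$ be the set where the maximal functions of its squared Hessian and of the error in its Gram matrix are small. At these points the rescaled Hessian tends to $0$ in $L^2$, while the Gram matrix stays non-degenerate. Compare \cite[Section 2]{KW11}.

\item[(L5)] \cite{CC96}, \cite[Theorem 7.10]{CJN21} If $X=\R^n$, there are harmonic maps $u_i\colon B_R(z_i)\to\R^n$ converging uniformly to the identity. Any sequence of harmonic maps $u_i$ on $B_R(z_i)$ that converges uniformly to an isometry eventually maps $B_{R/4}(z_i)$ diffeomorphically onto a set containing $B_{R/8}(u_i(z_i))$.
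\end{enumerate}

\subsection{The groups $\Gamma_p$}\label{SS:groups}

Let $G=I\times\{1,\sigma\}\subseteq O(3)$ be the symmetry group of an icosahedron inscribed in $S^2$, where $I\cong A_5$ and $\sigma=-\mathrm{id}$. Labelling the vertices $\pm e_1,\dots,\pm e_6$ gives an action of $G$ on $\Z^6$ by signed permutations. The $I$-module $\Q^6$ is irreducible, and over $\Q(\sqrt5)$ it is the sum of the two irreducible $3$-dimensional representations.

Let $T=\R^6/\Z^6$. For a prime $p\equiv\pm1\pmod5$, the number $5$ is a square modulo $p$. Hence the $p$-torsion subgroup of $T$ is the sum of two irreducible $I$-modules of order $p^3$. We fix one of them, call it $E$, and set $\Gamma_p=E\rtimes G$. Both $\Gamma_p$ and $E\rtimes\langle\sigma\rangle$ have abelianisation $\Z/2$, generated by $\sigma$.

\begin{lemma}\label{L:algebra}
Let $F$ be $E$ or its dual $\hat E=\mathrm{Hom}(E,\R/\Z)$.
\begin{enumerate}
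\item Every non-zero vector in an $I$-invariant sublattice of $\Z^6$ of index $p^3$ has length at least $\sqrt p$. This applies to the kernel of every non-zero equivariant homomorphism $\Z^6\to F$.
\item For each non-zero $\gamma\in F$ there is a non-zero equivariant homomorphism $\iota\colon\Z^6\to F$ such that each $\iota(e_j)$ is a sum of ten elements of the form $\pm g\gamma$, $g\in I$.
\item If $v\in\Z^6$ and $0<|v|^2\leq3$, then $E$ meets the circle $\R v/\Z v\subseteq T$ only in $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The orbit of a vector $v\neq0$ spans $\Q^6$, so it generates a sublattice of index at most $|v|^6$.

(2) Let $H\subseteq I$ be the stabiliser of $\{\pm e_1\}$, which has order ten, and write $he_1=\epsilon(h)e_1$. Put $\pi=\sum_{h\in H}\epsilon(h)h$. Since $\Z^6$ is induced from $\epsilon$, the assignment $e_1\mapsto\pi\gamma'$ extends to an equivariant homomorphism for each $\gamma'\in F$. As $F$ is a quotient of $\Z^6$ and $\pi e_1=10e_1$, we have $\pi\neq0$ on $F$. By irreducibility, $\pi g\gamma\neq0$ for some $g\in I$.

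(3) Otherwise $v/p\in E$, which contradicts (1) for the sublattice $\{w\in\Z^6\mid w/p\in E\}$.
\end{proof}

\section{Connected Sums along Submanifolds}\label{S:blowup}

In this section we prove Theorem \ref{T:blowup}. We first construct the model for the normal directions.

\begin{proposition}\label{P:model}
Let $N^m$, $m\geq3$, have a core metric and let $\varepsilon>0$. Then $W=N\setminus\{\mathrm{pt}\}$ carries a complete metric $h$ and a function $u_0>0$ with
\[ \Delta u_0<0,\qquad \Ric^h>\varepsilon\tfrac{\Delta u_0}{u_0}h, \]
such that outside a compact set $h$ is Euclidean and $u_0=r^{-1/2}$, where $r$ is the Euclidean radius.
\end{proposition}

\begin{proof}
Attach $[0,\infty)\times S^{m-1}$ with the metric $dt^2+b(t)^2ds_{m-1}^2$ to the core. We take $b(0)$ to be the radius of the boundary and $b'(0)=2c$, with $c>0$ so small that Theorem \ref{T:glue} applies. We require $b''<0$ on $[0,1)$ and $b'(1)=c$. On $[1,\infty)$ we require
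\[ 0\leq bb''\leq\frac{\varepsilon c^2}{8(m-1)},\qquad b'\leq1,\qquad b'=1\text{ for large }t. \]
This is possible since $\int dt/b$ diverges. Then $\Ric\geq0$ on the core and for $t\leq1$, and $\Ric\geq-\varepsilon c^2/(8b^2)$ for $t\geq1$. For $t\geq1$ set $u_0=b^{-1/2}$, so that
\[ \frac{\Delta u_0}{u_0}=-\frac{b''}{2b}-\frac12\Big(m-\frac52\Big)\frac{b'^2}{b^2}\leq-\frac{c^2}{4b^2}. \]
Extend $-b^{m-1}u_0'$ to a function on $[0,\infty)$ that vanishes on $[0,\frac12]$ and has positive derivative elsewhere. This extends $u_0$ to $W$, with $\Delta u_0\leq0$ and strict inequality for $t>\frac12$. Finally, add a small multiple of a function that vanishes for $t\geq1$ and has negative Laplacian on the core and for $t\leq\frac34$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:blowup}]
We verify the hypothesis of Lemma \ref{L:spectral}. Fix $\varepsilon>0$ and a metric $g$ of $\Ric>0$ on $M$, and let $r$ be the distance to $S$. Since $m\geq3$, we have $\Delta r^{-1/2}<0$ near $S$. Let $\chi$ be a cut-off function equal to $1$ near $S$. For a large constant $K$, the function $u=K+\chi r^{-1/2}$ satisfies $\Ric>\varepsilon\frac{\Delta u}ug$ on $M\setminus S$.

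Suppose that the model of Proposition \ref{P:model} is Euclidean for $r\geq R$. In Fermi coordinates, replace the tube $\{r\leq\lambda R\}$ by the compact part of $S\times W$, with metric $g_S+\lambda^2h$ and function $u=K+\lambda^{-1/2}u_0$. On $\{\lambda R\leq r\leq2\lambda R\}$ interpolate between this metric and $g$ by a fixed cut-off function of $r/\lambda$.

As $\lambda\to0$, the modified region, rescaled by $\lambda^{-1}$, converges smoothly to a subset of $\R^{\dim S}\times W$, uniformly along $S$. Moreover, $\lambda^{1/2}u\to u_0$. On $\R^{\dim S}\times W$ the required inequality holds strictly, and in the flat directions this is because $\Delta u_0<0$. Hence it holds on $M\#_SN$ for small $\lambda$.
\end{proof}

\section{Positive Ricci Curvature with Fundamental Group $\Gamma_p$}\label{S:exist}

In this section we prove Theorem \ref{T:exist}. The prime $p$ is fixed and $a>0$ is a small parameter. The symbols $O$ and $o$ refer to $a\to0$, and $c,C$ are positive constants independent of $a$.

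We let $\Gamma_p$ act on $S^2\times T$ as follows. The group $E$ acts by translations of $T$, the group $I$ acts linearly on both factors, and
\[ \sigma(x,y)=\big(-x,\ (\tfrac12,\dots,\tfrac12)-y\big). \]
Note that $\sigma$ reverses the orientation. An element of $\Gamma_p$ that acts on $S^2$ as a reflection fixes a vertex $e_j$. It therefore translates $y_j$ by an element of $\frac12+\frac1p\Z$, and has no fixed point. Hence the action is free except over the $62$ points $P\in S^2$ that lie on rotation axes.

For such a point $P$, let $m\in\{2,3,5\}$ be the order of its stabiliser $I_P$. The stabiliser $G_P$ has order $2m$. Let $J$ and $J'$ be the sets of indices of the vertices closest and second closest to $P$. They are disjoint, $|J|\leq3$, $|J'|=m$, and $I_P$ permutes each of them cyclically. When working near $P$, we change signs so that these vertices are $e_j$, $j\in J\cup J'$.

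We shall remove discs from $S^2$ and fill in \emph{blocks}. Up to diffeomorphism, a block is obtained from $D^2\times T$ by deleting tubes around subtori of codimension at least three and collapsing a family of parallel circles on the new boundary. The collapsed boundary is a submanifold of codimension two, called the \emph{horizon}. We say that a metric on a block has \emph{boundary data} $(u_l;k_0,k_l)$ if it induces $d\theta^2+\sum_{l=1}^6u_l^2dy_l^2$ on $S^1\times T$, and $\partial_\theta$, $\partial_{y_l}$ are principal directions with principal curvatures $k_0$, $k_l$.

\subsection{The blocks}

By \eqref{EQ:conf}, in dimension $8$ we have
\begin{equation}\label{EQ:conf8}
\Ric^{e^{-2t\Phi}g}=\Ric^g+t\big(6\Hess\Phi+(\Delta\Phi) g\big)+O(t^2|d\Phi|^2).
\end{equation}

\begin{lemma}\label{L:MKN}
For small $a$ there are numbers $\tau_0=4\pi ae^{O(a)}$ and $\nu_0=O(a^2)$ with the following property. Let $i\neq j$, let $N$ be a positive multiple of $p$, and let $a^{-1/4}\leq\log\rho_0\leq a^{-1/2}$. Then there is a block that collapses the $e_i$-circles and has $\Ric\geq0$, with $\Ric>0$ near the boundary. Its boundary data are
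\[ u_i=\tau_0\rho_0^{2a-1},\qquad u_j=Ne^{\nu_0}\rho_0^{a^2-1},\qquad k_0=1+o(1),\qquad k_l=\alpha_l+o(a^2), \]
where $\alpha_i=a$, $\alpha_j=a^2-a$ and $\alpha_l=0$ otherwise. The other four $u_l$ can be prescribed arbitrarily. The action of $E$ on the boundary extends to a free isometric action.
\end{lemma}

\begin{proof}
We recall the periodic Schwarzschild metric, see \cite{My87,KN94} and \cite[Sections II--IV]{FF03}. In cylindrical coordinates $(\rho,\theta,z)$ on $\R^3$, and with $K_0$ the modified Bessel function, let
\[ U=a\log\rho-\sum_{k\geq1}\frac{2\sin(\pi ka)}{\pi k}K_0(2\pi k\rho)\cos(2\pi kz). \]
This is the potential of the rods $\{\rho=0,\ |z-k|\leq\frac a2\}$, $k\in\Z$. Let $\nu$ solve $\nu_\rho=\rho(U_\rho^2-U_z^2)$ and $\nu_z=2\rho U_\rho U_z$, with $\nu=0$ on the axis between the rods. Then
\[ e^{2U}d\tau^2+e^{-2U}\big(e^{2\nu}(d\rho^2+dz^2)+\rho^2d\theta^2\big) \]
is Ricci-flat and $1$-periodic in $z$. It extends smoothly over horizons $S^2$, one for each rod, if $\tau$ has period $\tau_0=4\pi ae^{-2\hat u}$. Here $\hat u=O(a)$ is the value, at the ends of a rod, of $U$ minus the potential of that rod.

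For $\rho\geq1$ the series gives
\[ U=a\log\rho+O(ae^{-\rho}),\qquad \nu=a^2\log\rho+\nu_0+O(e^{-\rho}), \]
with the same bounds for derivatives of the error terms. On the plane $z=\frac12$ we have $U_z=0$, and $U_\rho=O(a)$ for $\rho\leq1$. Integrating $\nu_\rho$ along this plane gives $\nu_0=O(a^2)$.

Put $\tau=\tau_0y_i$ and $z=Ny_j$, restrict to $\rho\leq\rho_0$, and take the product with a flat $4$-torus. Multiply the metric by a constant so that $|d\rho|=1+o(1)$ near $\rho=\rho_0$. Then $\Hess\rho=o(1)$ there. Use a cut-off function supported in $\{\rho\geq\rho_0-2\}$ to delete the exponentially small terms for $\rho\geq\rho_0-1$. This creates Ricci curvature of size $O(e^{-\rho_0})$.

Next, multiply the metric by $e^{-2t\Phi}$, where $t=\rho_0^{-2}$ and $\Phi=F(\rho-\rho_0)$. Here $F$ is a fixed smooth function that vanishes on $(-\infty,-3]$ and satisfies $F''\geq F'>0$ on $(-3,0]$. By \eqref{EQ:conf8} we now have $\Ric\geq0$, with $\Ric>0$ for $\rho>\rho_0-3$.

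Finally, rescale so that the $\theta$-circle on the boundary has radius $1$. Then $u_i$ and $u_j$ are as stated. Up to errors $O(\rho_0^{-1})$, the principal curvatures are $e^{-\nu}(1-a)$ and $e^{-\nu}\alpha_l$, where $e^{-\nu}=1+O(a^{3/2})$. The group $E$ acts since $p\mid N$, and it acts freely by Lemma \ref{L:algebra}(3).
\end{proof}

The important feature of this block is that $\sum_l\alpha_l=a^2$ is positive. The second block removes the fixed points over $P$.

\begin{lemma}\label{L:Schw}
Let $(u_l)$ be $G_P$-invariant, with $u_i\leq a^4$ for $i\in J$ and $u_j\geq10p$ for $j\in J'$. For small $a$ there is a block of $\Ric>0$ with boundary data $u_l$, $k_0=1-2a^3$ and $k_l=-2a^3$. The action of $E\rtimes G_P$ on the boundary extends to a free isometric action.
\end{lemma}

\begin{proof}
Start with the flat metric $|dx|^2+\sum u_l^2dy_l^2$ on $D^2\times T$. Let $v=\sum_{i\in J}e_i$ and
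\[ Z=\{0\}\times\{y\in T\mid py_j=py_{j'}\text{ for all }j,j'\in J'\}. \]
This is an invariant union of parallel subtori of codimension $m+1$, which are tangent to $v$ and have normal injectivity radius at least $1$. It contains all fixed points of non-trivial elements of $E\rtimes G_P$. Let $r$ be the distance to $Z$, and let $d\tau$ be the parallel unit $1$-form in the direction of $v$.

Choose $s=O(a^4)$ so that the $v$-circles have length $4\pi s/(m-1)$. Let $\chi(r)$ be a cut-off function with $\chi=1$ for $r\leq\frac14$ and $\chi=0$ for $r\geq\frac12$, and put $V=1-\chi\,(s/r)^{m-1}$. Delete $\{r<s\}$, collapse the $v$-circles on $\{r=s\}$, and replace $d\tau^2+dr^2$ by $Vd\tau^2+V^{-1}dr^2$. For $r\leq\frac14$ the resulting metric is locally the product of a flat space with the Schwarzschild metric on $\R^2\times S^m$. It is therefore smooth, and $\Ric=O(s)$ everywhere.

For $r\leq\frac14$ the function $r$ is smooth and convex, and
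\[ \Delta r=V'+mV/r\geq1/r. \]
In orthonormal polar frames, the Hessian of $|x|^2$ differs from the flat one by $O(s/r)$. Hence, for a large constant $A$ independent of $a$, the function $\Phi=|x|^2-1+As\chi r$ satisfies
\[ 6\Hess\Phi+(\Delta\Phi)g\geq(4-O(s))g,\qquad |d\Phi|\leq C. \]
By \eqref{EQ:conf8}, multiplying the metric by $e^{-2a^3\Phi}$ gives $\Ric>0$ and the stated boundary data.

It remains to check that the action is free on the horizon. For $E$ this is Lemma \ref{L:algebra}(3). The functions $py_j$, $j\in J'$, are invariant under $E$ and along the $v$-circles. A non-trivial rotation permutes them cyclically and rotates $x$, so its fixed points would have $r=0$. A reflection permutes them and adds $\frac12$ to each. It has no fixed point on the horizon, since there these functions almost agree.
\end{proof}

\subsection{The metric outside the blocks}

Set $\delta=a^2/12$, $L=a^{-5/4}$ and $\kappa=a^{3/2}$. Near each $P$ let $w$ be the stereographic coordinate centred at $P$, multiplied by $e^L$.

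For one point $P$ in each of the three $G$-orbits, choose a point $Q$ with $|w(Q)|=1$ that does not lie on a mirror, with $w(Q)$ independent of $a$. Also choose indices $i(Q)\in J$ and $j(Q)\in J'$. We extend these choices $G$-equivariantly. The points $P$ and $Q$ are called \emph{punctures}. They form $62$ \emph{clusters}, each consisting of a point $P$ and $2m$ points $Q$. Let $B$ be the complement in $S^2$ of the discs $\{|w-w(A)|<a^3\}$ around all punctures $A$.

For a puncture $A$ let $g_A(x)=\log|x-A|$, with the distance taken in $\R^3$. Then $\Delta g_A=-\frac12$ away from $A$. Let $\alpha_l(Q)$ be the numbers of Lemma \ref{L:MKN} for the indices $i(Q),j(Q)$, and put
\[ X_l=\sum_Q\big(\alpha_l(Q)-2\delta\big)g_Q. \]
By the choice of $\delta$ we have $\sum_lX_l=0$. Since $G$ permutes the indices transitively, the sum of the coefficients in $X_l$ is independent of $l$, and hence is zero. So each $X_l$ is harmonic on $B$.

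We need a superharmonic correction in each cluster. Let $\psi_0(r)$ vanish for $r\geq3$ and satisfy $r\psi_0'=\exp(-r^{1/10}/(3-r))$ for $r<3$. As a radial function on the plane, it satisfies $-\Delta\psi_0\geq\frac1{30}r^{-9/10}|\nabla\psi_0|$. Let $\psi_1(r)$ be smooth for $r>0$, equal to $-\log r-10r^{1/10}$ for small $r$, and zero for $r\geq\frac12$. In each cluster set
\[ \Psi=\sum_Q\psi_0(|w-w(Q)|)+c_0\psi_1(|w|), \]
and extend $\Psi$ by zero. Fix $c_0>0$ so small that, in the coordinate $w$,
\begin{equation}\label{EQ:Psi}
-\Delta\Psi\geq c\,r^{-9/10}|\nabla\Psi|\ \text{ everywhere},\qquad -\Delta\Psi\geq c\,r^{-19/10}\ \text{ for small }r.
\end{equation}
Here $r$ is the distance to the nearest puncture.

Finally, let $\varphi(t)=-t/100-\kappa t^2$, and let $m_A$ be the value of $m$ for the cluster of $A$. We define
\[ \phi=\sum_A\frac{\varphi(g_A)}{2m_A+1},\qquad U_*=-L+\varphi(-L),\qquad U_l=U_*+X_l+\delta\Psi, \]
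and we consider the $\Gamma_p$-invariant metric
\begin{equation}\label{EQ:outer}
e^{2\phi}ds_2^2+\sum_{l=1}^6e^{2U_l}dy_l^2\qquad\text{on }B\times T.
\end{equation}

\begin{lemma}\label{L:outer}
For small $a$, the metric \eqref{EQ:outer} has $\Ric\geq0$, and $\Ric>0$ near the boundary.
\end{lemma}

\begin{proof}
We use \eqref{EQ:torus} with $\bar U=6U_*+6\delta\Psi$. In the torus directions, the Ricci curvature has the sign of
\[ \delta\big(-\Delta\Psi-6\langle\nabla\Psi,\nabla U_l\rangle\big). \]
This vanishes outside the support of $\Psi$. On the support we have $|\nabla U_l|\leq Ca/r$ and $r\geq a^3$. By \eqref{EQ:Psi}, the second term is $O(a^{7/10})$ times the first, so the expression is at least $-\frac12\delta\Delta\Psi$.

In the directions of $B$ we use the round metric, and let $d$ be the distance to the nearest puncture. Since $\kappa L\to0$, we have $|\nabla\phi|\leq C/d$. So the last two terms in \eqref{EQ:torus} are $O(a^2/d^2)$. The first term is $(1-\Delta\phi)ds_2^2$. The coefficients $1/(2m_A+1)$ add up to $62$, and
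\[ \Delta\varphi(g_A)\leq\tfrac1{200}+\kappa-2\kappa|\nabla g_A|^2. \]
Hence $1-\Delta\phi\geq\frac12+c\kappa/d^2$, which dominates because $a^2=o(\kappa)$.
\end{proof}

\subsection{Proof of Theorem \ref{T:exist}}

We first make the metric rotationally symmetric near each puncture. On the annulus $a^3\leq r\leq3a^3$, use the cylindrical metric $|dw|^2/r^2$. In $C^2$, the functions $U_l$ differ from radial functions by $O(a^4)$. The logarithm of the conformal factor differs from a radial function by $O(a^3)$. We cut off these errors for $r\leq2a^3$. By the proof of Lemma \ref{L:outer}, the positive terms on the annulus are at least $ca^{23/10}$ in the torus directions and $c\kappa$ in the base directions. So $\Ric>0$ is preserved. For the same reason, we may change the boundary value of any $U_l$ by $O(a^4)$.

Let $\lambda$ be the radius of a boundary circle of $B$ in the cluster of $P$. On this circle, $g_A=-L+O(\log\frac1a)$ if $A$ belongs to the cluster, and $g_A=O(1)$ otherwise. Thus $\log\lambda=U_*+O(\log\frac1a)$. As $G_P$ is transitive on $J$ and on $J'$, the numbers $u_l=e^{U_l}/\lambda$ satisfy
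\begin{equation}\label{EQ:sizes}
\log u_i=-\Big(\frac{2m}{|J|}+o(1)\Big)a^{-1/4}\quad(i\in J),\qquad \log u_j=(2+o(1))a^{-1/4}\quad(j\in J').
\end{equation}
Let $k_0'$ and $k_l'$ be $\lambda$ times the principal curvatures of the boundary, taken with respect to the normal pointing away from the puncture. Then
\begin{equation}\label{EQ:kprime}
k_0'=1-\frac1{100(2m+1)}+o(1),\qquad k_l'=\begin{cases}\alpha_l(Q)-\delta+o(a^2)&\text{at }Q,\\ -c_0\delta+o(a^2)&\text{at }P.\end{cases}
\end{equation}

At $P$ we insert the block of Lemma \ref{L:Schw}, scaled by $\lambda$. Its hypotheses hold by \eqref{EQ:sizes}.

At $Q$ we insert the block of Lemma \ref{L:MKN} for $i=i(Q)$ and $j=j(Q)$, scaled by $\lambda$. The equation $u_i=\tau_0\rho_0^{2a-1}$ determines $\rho_0$, which lies in the permitted range by \eqref{EQ:sizes}. Since $u_j\geq1$ and $\rho_0$ is exponentially large, a change of $U_j$ by $O(a^4)$ achieves $u_j=Ne^{\nu_0}\rho_0^{a^2-1}$ with $N$ a multiple of $p$.

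All choices are made equivariantly. We obtain a closed manifold $\tilde M$ with a free action of $\Gamma_p$. By \eqref{EQ:kprime}, at every seam we have $k_0>k_0'$ and $k_l>k_l'$. Theorems \ref{T:glue} and \ref{T:Ehrlich} therefore give a metric of $\Ric>0$ on $M=\tilde M/\Gamma_p$.

The complement of the horizons in $\tilde M$ is the complement of tubes of codimension at least three in $S^2\times T$. Hence $\pi_1(\tilde M)$ is generated by the $e_i$-circles, and each of these is collapsed in some block. So $\tilde M$ is simply-connected and $\pi_1(M)\cong\Gamma_p$. Since $\sigma$ reverses the orientation, $M$ is non-orientable.\qed

\section{The Obstruction}\label{S:obstr}

In this section we prove Theorem \ref{T:obstr}. Let $M$ be as in the theorem, with universal cover $\tilde M$. Put $M_0=\tilde M/E$, so that $M_1=M_0/\sigma$. The element $\sigma$ reverses the orientation of $M_0$, and $w_1(M_1)$ is the only non-zero class in $H^1(M_1;\Z/2)$. In this section, constants are independent of $p$.

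For $x\in M_0$ and $\gamma\in E$ let $|\gamma|_x=d(\tilde x,\gamma\tilde x)$. Since $E$ is abelian, this does not depend on the lift $\tilde x$. We set
\begin{gather*}
\ell(x)=\min_{\gamma\neq0}|\gamma|_x,\qquad\rho(x)=\max_\gamma|\gamma|_x,\qquad\mu(x)=\max_{g\in I}d(x,gx),\\
N_x(r)=\#\{\gamma\in E\mid|\gamma|_x\leq r\}.
\end{gather*}
The functions $\ell,\rho,\mu$ are $G$-invariant and $2$-Lipschitz. For $g\in I$ we have $|g\gamma|_{gx}=|\gamma|_x$, and hence $|g\gamma|_x\leq|\gamma|_x+2\mu(x)$. Volume comparison in $\tilde M$ gives
\begin{equation}\label{EQ:BG}
\ell\leq Cp^{-3/8}\rho,\qquad N_x(\varepsilon\rho(x))\geq c\,\varepsilon^8p^3\quad(0<\varepsilon\leq1).
\end{equation}

We argue by contradiction, using a sequence of counterexamples with $p\to\infty$. We pass to subsequences freely and suppress the index. The main step is the following proposition.

\begin{proposition}\label{P:loop}
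After rescaling, there are an orientation-reversing loop $c$ in $M_1$ and elements $\beta_1,\dots,\beta_6\in E$ with the following property. For every sequence of points $\tilde y\in\tilde M$ over $c$, we have equivariant convergence
\[ (\tilde M,\tilde y,E)\to(\R^8,0,\R^6), \]
where $\R^6$ acts by translations, and the $\beta_j$ subconverge to a basis of $\R^6$.
\end{proposition}

We prove it in Subsections \ref{SS:move}--\ref{SS:dim}, and deduce the theorem in Subsection \ref{SS:SW}.

\subsection{The icosahedral group moves some orbit}\label{SS:move}

The first lemma excludes that $\tilde M$ looks everywhere like a bundle of $6$-tori which are preserved by $I$.

\begin{lemma}\label{L:move}
There is $\eta>0$ such that, for large $p$, some $z\in M_0$ satisfies $\mu(z)\geq\eta\rho(z)$.
\end{lemma}

\begin{proof}
Suppose that $\mu\leq\eta\rho$ everywhere. The constants below do not depend on $\eta$, which is chosen small in terms of them. We write $\|\gamma\|_x=|\gamma|_x/\rho(x)$, and we use $|\cdot|$ for the distance to $0$ in a torus.

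\emph{Step 1: a small character.} This is a standard Fourier argument in the style of Bogolyubov. Fix $x$ and let $S_\varepsilon=\{\gamma\mid\|\gamma\|_x\leq\varepsilon\}$. Let $\Xi_\varepsilon$ be the set of $\chi\in\hat E$ for which $\cos2\pi\chi$ has average at least $\frac12$ on $S_\varepsilon$. By Parseval's identity and \eqref{EQ:BG},
\begin{equation}\label{EQ:Xi}
\#\Xi_\varepsilon\leq4p^3/\#S_\varepsilon\leq C\varepsilon^{-8}.
\end{equation}
The function $F=\|\cdot\|_x$ is at most $\frac14$ on $S_{1/4}$ and at least $\frac34$ on a translate of $S_{1/4}$. So its variance is bounded below. The triangle inequality and Parseval's identity give
\begin{equation}\label{EQ:Parseval}
\sum_\chi|\hat F(\chi)|^2\,|e^{2\pi i\chi(\gamma)}-1|^2\leq\|\gamma\|_x^2.
\end{equation}
Averaging over $S_\varepsilon$ yields $\sum_{\chi\notin\Xi_\varepsilon}|\hat F(\chi)|^2\leq\varepsilon^2$. Taking a fixed small $\varepsilon$ and using \eqref{EQ:Xi}, we find $\chi\neq0$ with $|\hat F(\chi)|\geq c$. By \eqref{EQ:Parseval}, it satisfies $|\chi(\gamma)|\leq C\|\gamma\|_x$ for all $\gamma$.

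Applying Lemma \ref{L:algebra}(2) to $\chi$ gives $\iota_x\colon\Z^6\to\hat E$. The characters $\iota_x(e_j)$ form an injective equivariant homomorphism
\[ \theta_x\colon E\to T\qquad\text{with}\qquad|\theta_x(\gamma)|\leq C(\|\gamma\|_x+\eta). \]
Call $\gamma$ \emph{small at $x$} if $\|\gamma\|_x\leq10\eta$. For such $\gamma$, let $\tilde\theta_x(\gamma)\in\Q^6$ be the lift of $\theta_x(\gamma)$ near $0$. This lift is additive and equivariant on small elements. By \eqref{EQ:BG} there is $\gamma_0\neq0$ with $\|\gamma_0\|_x\leq\eta/2$. Since $\Q^6$ is irreducible, the vectors $\tilde\theta_x(g\gamma_0)$, $g\in I$, span it.

\emph{Step 2: comparison of nearby points.} Call $x,y$ \emph{neighbours} if $d(x,y)\leq\eta\min\{\rho(x),\rho(y)\}$, both in $M_0$ and in $\tilde M$. In this case $|\theta_y(\gamma)|\leq C(\|\gamma\|_x+\eta)$ as well. Let $N$ be a large integer and suppose that $\eta\leq c/N$. For $v,v'\in\{1,\dots,N\}^6$, the characters $\iota_x(v)+\iota_y(v')$ lie in $\Xi_{c/N}$. There are $N^{12}$ pairs $(v,v')$, but at most $CN^8$ such characters by \eqref{EQ:Xi}.

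For a suitable fixed $N$ we therefore get a relation $\iota_x(v)=\iota_y(v')$ with $(v,v')\neq0$ bounded. By Lemma \ref{L:algebra}(1), $v\neq0$. Choosing six independent vectors $gv$ gives bounded integer matrices $D,D'$ with $\det D\neq0$ and $D\theta_x=D'\theta_y$. If $\eta$ is small, then $A_{xy}=D^{-1}D'$ satisfies
\[ \tilde\theta_x(\gamma)=A_{xy}\tilde\theta_y(\gamma)\qquad\text{for all $\gamma$ that are small at $x$ and $y$}. \]
By the last sentence of Step 1, this identity determines $A_{xy}$. Hence $A_{xx}=1$, and $A_{xy}A_{yz}=A_{xz}$ for mutual neighbours.

\emph{Step 3: a holonomy.} Fix a point $x_0$, an element $\gamma_0$ for it as in Step 1, and $g\in I$ with $g\gamma_0\neq\gamma_0$. For $\tilde x\in\tilde M$ choose $b(\tilde x)\in E$ such that $(b(\tilde x),g)\in\Gamma_p$ moves $\tilde x$ by at most $\mu(x)$. We can arrange that $b(\gamma\tilde x)=b(\tilde x)+\gamma-g\gamma$. For neighbours $\tilde x,\tilde y$ we have $\|b(\tilde y)-b(\tilde x)\|_x\leq5\eta$. The affine maps
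\[ w\mapsto A_{xy}w+\tilde\theta_x\big(b(\tilde y)-b(\tilde x)\big) \]
of $\R^6$ satisfy the cocycle identity on triples of mutual neighbours. They therefore define a representation of $\pi_1(\tilde M)$. The closed chain $\tilde x_0,\gamma_0\tilde x_0,\dots,(p\gamma_0)\tilde x_0$ is mapped to the translation by $p\,\tilde\theta_{x_0}(\gamma_0-g\gamma_0)\neq0$. This contradicts $\pi_1(\tilde M)=1$.
\end{proof}

\subsection{Transport along geodesics}

\begin{lemma}\label{L:transport}
Let $c\colon[0,L]\to M_0$ be a minimising unit-speed geodesic and let $x,y\in c([\delta L,(1-\delta)L])$. There are $C$ and a positive integer $K$, depending only on $\delta$, such that for $p>C$ and $r\leq L/C$ the following hold.
\begin{enumerate}
\item $\vol B_r(\tilde x)\leq C\vol B_r(\tilde y)$ and $N_x(r)\leq CN_y(r)$.
\item If $|\gamma|_x\leq r$, then $|K\gamma|_y\leq Cr$.
\end{enumerate}
\end{lemma}

\begin{proof}
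Suppose that $E$ acts freely and isometrically on a closed manifold $Z$ of $\Ric\geq0$. By volume doubling, the number of elements that move $z$ by at most $r$ is comparable to $\vol B_r(z)/\vol B_r([z])$, with constants depending only on $\dim Z$. Applying (L3) in $\tilde M$ and in $M_0$ now gives (1).

For (2), extend $\gamma\neq0$ to a basis of $E$. Let $\gamma$ rotate a circle of length $pr$ by the distance $r$, and let the other two basis elements rotate two very long circles by a $p$-th of their length. Let $Z$ be the product of $\tilde M$ with these three circles. Lifts of $c$ are minimising in $Z$ and in $Z/E$, so the counting estimate in (1) also holds for $Z$, with a constant $C_1$ independent of the circles.

Let $k$ be an integer with $k\geq2C_1$. Over $x$, the elements $j\gamma$ with $1\leq j\leq k$ have displacement at most $2kr$. Hence over $y$ some non-zero element has displacement at most $2kr$. Its action on the circles shows that it equals $j\gamma$ with $0<|j|\leq2k$. So we can take $K=(2k)!$.
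\end{proof}

\subsection{Counting dimensions}\label{SS:dim}

\begin{lemma}\label{L:dim}
Let $z\in M_0$ be base points such that, after rescaling, $\mu(z)\leq1$ and $\ell\to0$ uniformly on balls of bounded radius around $z$. Suppose that the limit of $(M_0,z)$ has a $k$-regular point with $k\geq2$. Then $k=2$. If in addition $\diam M_0=1$, then the conclusion of Proposition \ref{P:loop} holds.
\end{lemma}

\begin{proof}
Let $B$ be the union of the $I$-translates of a ball around $z$ of fixed radius, whose limit contains the regular point in its interior. Put $G'=I$. If $\diam M_0=1$, take $B=M_0$ and $G'=G$ instead.

\emph{Step 1: generic geodesics.} Call $x,y\in B$ \emph{related} if $d(x,y)\geq\delta$ and they are joined by a geodesic that is still minimising when prolonged by $\delta\,d(x,y)$ beyond either one of its ends. By volume comparison, and because the limit is not a point, the proportion of unrelated pairs tends to $0$ as $\delta\to0$, uniformly along the sequence.

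Let $\mathcal S\subseteq B$ be the set from (L4). For a suitable fixed $\delta$, there is $x\in\mathcal S$ that is related to all of $B$ except a set of relative volume less than $\frac1{120}$. Since $|G'|\leq120$, some $y_0\in B$ is related to $gx$ for all $g\in G'$. Let $\mathcal T$ be the union of the geodesics from the points $gx$ to $y_0$. Passing through their midpoints and through $y_0$, we see that the conclusions of Lemma \ref{L:transport} hold for any two points of $\mathcal T$, with larger constants.

\emph{Step 2: a lattice of rank six.} Put $\ell_0=\ell(x)$ and choose $\gamma$ with $|\gamma|_x=\ell_0$. Since $|g\gamma|_{gx}=\ell_0$, we have $|gK\gamma|_y\leq C\ell_0$ for all $g\in I$ and $y\in\mathcal T$. Lemma \ref{L:algebra}(2), applied to $K\gamma\neq0$, gives $\iota\colon\Z^6\to E$ with
\begin{equation}\label{EQ:iota}
|\iota(e_j)|_y\leq C\ell_0\qquad\text{for all }y\in\mathcal T.
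\end{equation}
By Lemma \ref{L:algebra}(1), $\iota$ is injective on any fixed ball once $p$ is large. Thus $N_x(R\ell_0)\geq cR^6$ for each fixed $R\geq1$ and large $p$.

Let $(Y,o,A)$ be the limit of $(\ell_0^{-1}\tilde M,\tilde x,E)$. By (L4) and (L1) we have $Y=\R^k\times Y'$, with $A$ acting trivially on $\R^k$. The set $\Z^k\times Ao$ is $1$-separated and has at least $cR^{k+6}$ points in $B_R(o)$. Volume comparison bounds this number by $CR^8$. Hence $k=2$, and $Ao$ has at most $CR^6$ points in $B_R(o)$ for $R\geq1$.

\emph{Step 3: the limit is Euclidean.} On a tangent cone at infinity of $Y$, the normalised counting measures of $\Z^2\times Ao$ subconverge to a non-zero measure that gives mass at most $Cr^8$ to each $r$-ball. So this cone has Hausdorff dimension at least $8$. It is also a limit of rescalings of $\tilde M$, which by (L1) do not collapse. Therefore $\vol B_{R\ell_0}(\tilde x)\geq c(R\ell_0)^8$ for each fixed $R$ and large $p$.

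Now let $y\in\mathcal T$ be any sequence of points, and let $(Y,o,A)$ denote the limit of $(\ell_0^{-1}\tilde M,\tilde y,E)$. By Lemma \ref{L:transport}(1), $Y$ has Euclidean volume growth and $N_y(R\ell_0)$ is comparable to $R^6$. Since non-zero elements of $E$ have order $p$, the bound on $N_y(\ell_0)$ gives $\ell(y)\geq c\ell_0$. Thus $A$ is discrete. As $y$ lies in the interior of a minimising geodesic of $M_0$, the space $Y$ has a factor $\R$ on which $A$ acts trivially.

A tangent cone at infinity of $Y$ is a metric cone, whose vertices form a Euclidean factor $\R^j$. The limit of $\R\times Ao$ consists of images of a vertex under isometries, so it lies in $\R^j$. As above, it has Hausdorff dimension at least $7$. Hence $j\geq7$. Half-spaces are excluded by (L1), so $Y=\R^8$.

The discrete abelian group $A$ preserves a hyperplane $\R^7$ and has growth of order $R^6$. By Bieberbach's theorem, it acts as a lattice of translations on a $6$-dimensional affine subspace of $\R^7$. It also preserves the orientation. Indeed, let $\gamma\in E$ converge to $\bar\gamma\in A$ and let $u$ be a harmonic chart as in (L5). Then $u\circ\gamma$ and $\bar\gamma\circ u$ are joined by a segment of local diffeomorphisms, and $\gamma$ preserves the orientation. It follows that $A$ is a lattice of rank six that acts on all of $\R^8$ by translations. By \eqref{EQ:iota} and Lemma \ref{L:algebra}(1), the $\iota(e_j)$ subconverge to linearly independent elements of $A$.

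Finally, assume that $\diam M_0=1$. Let $c$ be the image in $M_1$ of the path in $\mathcal T$ from $x$ through $y_0$ to $\sigma x$. This loop reverses the orientation. The convergence just proved holds for all sequences in $\mathcal T$, and is therefore uniform. Let $\Lambda\to\infty$ be a sufficiently slow sequence of integers. Rescaling by $(\Lambda\ell_0)^{-1}$ and setting $\beta_j=\Lambda\,\iota(e_j)$ gives the conclusion of Proposition \ref{P:loop}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:loop}]
Normalise $\diam M_0=1$ and let $z$ be the point from Lemma \ref{L:move}. Then $\rho(z)\leq1/\eta$, so $\ell\to0$ uniformly by \eqref{EQ:BG}. If $I$ acts non-trivially on the limit of $M_0$, then by (L2) this limit has a $k$-regular point with $k\geq2$, and Lemma \ref{L:dim} finishes the proof.

Otherwise $\max\mu\to0$. Then $M_0/I$ contains a minimising unit-speed geodesic $c$ of length $\frac13$ that starts at the image of $z$. Put
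\[ \varepsilon=\max\{6\max\mu,\ p^{-1/4}\}, \]
which tends to $0$. The ratio $\mu(c(t))/t$ is at least $2$ for $t=\mu(z)/4$, and at most $\varepsilon$ for $t=\frac16$. Choose $t$ between these values with $\mu(c(t))=\varepsilon t$, and let $z'\in M_0$ lie over $c(t)$.

Since $\rho(z)\leq4t/\eta$, on $B_t(z')$ we have $\ell\leq Cp^{-3/8}t=o(\varepsilon t)$. So Lemma \ref{L:dim} applies at $z'$ after rescaling by $(\varepsilon t)^{-1}$. At this scale $c$ converges to a line. By (L1), the limit of $(M_0,z')$ is therefore $\R\times X'$, with $I$ acting trivially on $\R$. The action on $X'$ is non-trivial because $\mu(z')=1$. By (L2), the limit has a $k$-regular point with $k\geq3$. This contradicts Lemma \ref{L:dim}.
\end{proof}

\subsection{Proof of Theorem \ref{T:obstr}}\label{SS:SW}

We work at the scale of Proposition \ref{P:loop}. Around any point over $c$, (L5) provides a harmonic chart $u$ on a ball of large fixed radius. We choose it so that $E$ converges to the translations of $\R^6\times\{0\}$, and the $\beta_j$ converge to a positively oriented basis.

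\emph{Step 1: $M_1$ looks like a plane along $c$.} Suppose that elements $\tau\in E\sigma$ have bounded displacement at points over $c$. They are involutions, so they subconverge to an isometric involution $\bar\tau$ of $\R^8$, which has a fixed point. The map $\frac12(u+\bar\tau\circ u\circ\tau)$ is harmonic, equivariant and close to $u$. By (L5) it is a diffeomorphism from a large ball onto a set containing that fixed point. Hence $\tau$ has a fixed point, which is impossible.

So $M_1$ converges to $\R^2$ at all points of $c$, and loops of bounded diameter near $c$ preserve the orientation. The last two components of $u$ give Gromov--Hausdorff approximations to $\R^2$, which we call \emph{planar charts}.

\emph{Step 2: a simple polygon.} Take a maximal $1$-separated subset of the image of $c$, and join points at distance at most $5$ by minimising geodesics. This graph contains an orientation-reversing cycle. Let $\mathcal C$ be one with the fewest edges. The number of its edges tends to infinity, and it has no chord, since a chord would split it into two shorter cycles, one of them orientation-reversing.

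In a limit of planar charts, $\mathcal C$ is thus a polygon whose edges have length in $[1,5]$, and whose non-adjacent vertices have distance at least $5$. In particular, its angles are at least $\pi/3$. Two non-consecutive edges can be labelled $PQ$ and $P'Q'$ with $|PP'|,|QQ'|\geq5$. If they met, we would have
\[ 10\leq|PP'|+|QQ'|\leq|PQ|+|P'Q'|\leq10. \]
The equality case forces $Q=P'$ or $P=Q'$, which is false. By compactness, non-consecutive edges of $\mathcal C$ have distance at least $10r$, for a fixed $r\in(0,\frac1{100})$.

Let $\Omega$ and $\Omega_e$ be the open $r$-neighbourhoods in $M_1$ of $\mathcal C$ and of an edge $e$. Only consecutive sets $\Omega_e$ meet, so the nerve of this cover is a circle.

\emph{Step 3: the tangent bundle over $\Omega$.} For each edge $e$ choose a harmonic chart $u_e$ around a lift of one of its vertices. A point $y\in\Omega_e$ has several lifts within distance $20$ of the centre of the chart, and they differ by elements of $E$. Average the coframes $du_e$ at these lifts, using a bump function, to obtain an $\R^8$-valued $1$-form $\omega_e$ on $\Omega_e$.

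For $\gamma\in E$ of bounded displacement, $u_e\circ\gamma-u_e$ is almost constant. So $\omega_e(y)$ is the differential of a harmonic map close to a translate of $u_e$, and by (L5) it is a coframe.

For consecutive edges $e,e'$, the charts differ, up to a deck transformation and a small error, by an isometry of $\R^8$ with linear part $A_e\in O(6)\times O(2)$. Conjugation by $E\rtimes\langle\sigma\rangle$ either fixes all $\beta_j$ or negates all of them. Hence $A_e\in SO(6)\times O(2)$. By (L5) again, the segment from $\omega_{e'}$ to $A_e\omega_e$ consists of coframes on $\Omega_e\cap\Omega_{e'}$.

Therefore $TM_1|_\Omega$ is pulled back from a bundle over the nerve with transition matrices $A_e$. In particular,
\[ w_2(M_1)|_\Omega=0. \]
Since $\mathcal C$ reverses the orientation, $\prod_e\det A_e=-1$. So the planar charts also reverse their orientation around $\mathcal C$.

\emph{Step 4: the support of $w_1$.} In each planar chart, a point of $\Omega$ at distance more than $r/4$ from $\mathcal C$ lies on a definite side of the polygon, and this side is locally constant. Label the two sides over each $\Omega_e$ by $\pm1$. Comparing labels on overlaps defines a real line bundle over $\Omega$, which is trivialised outside the $r/4$-neighbourhood of $\mathcal C$. We extend it trivially to $M_1$.

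By Step 3 the two sides are exchanged around $\mathcal C$, so this line bundle is non-trivial. Its first Stiefel--Whitney class is therefore $w_1(M_1)$. Hence $w_1(M_1)$ vanishes on the open set $\Omega'$ of points at distance more than $r/2$ from $\mathcal C$. As $M_1=\Omega\cup\Omega'$, we conclude that $w_1(M_1)\,w_2(M_1)=0$.\qed

\section{Proof of Theorem \ref{T:main}}\label{S:main}

Let $p\geq p_0$ be a prime with $p\equiv\pm1\pmod5$, and let $M$ be the manifold of Theorem \ref{T:exist}. Choose an embedded circle in $M$ that represents $\sigma$. Its normal bundle is $\xi\oplus\R^6$, where $\xi$ is the M\"obius line bundle. In a tubular neighbourhood, let $S$ be the sphere bundle of $\xi\oplus\R^3$. The radial direction and the remaining summand $\R^3$ trivialise the normal bundle of $S$. Let
\[ M'=M\#_S\overline{\C P}{}^2 \]
be the blow-up along $S$. Then $M'$ is non-orientable and $\pi_1(M')\cong\Gamma_p$. This gives (3), and Theorem \ref{T:blowup} gives (1).

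Let $S^1\subseteq S$ be a section, and let $\C P^1$ be a line in $\overline{\C P}{}^2\setminus D^4$. The fundamental group of the submanifold $S^1\times\C P^1\subseteq M'$ maps onto $\langle\sigma\rangle$, so this submanifold lifts to the cover $M_1'$ of Theorem \ref{T:obstr}. Along it, the total Stiefel--Whitney class of $M'$ is $(1+\alpha)(1+\beta)$, where $\alpha$ and $\beta$ generate $H^1(S^1;\Z/2)$ and $H^2(\C P^1;\Z/2)$. Thus $w_1(M_1')\,w_2(M_1')$ restricts to $\alpha\beta\neq0$.

By Theorem \ref{T:obstr}, $M'$ has no metric of $\Ric\geq0$, which is (2). Different primes give manifolds with different fundamental groups.\qed

\end{document}
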